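\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tauPS}{\tau^{\mathrm{PS}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BLOB}{\textsf{bLob}}

\title{Tight geodesic balls up to half the injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a contact $(2n+1)$--manifold carry a compatible metric which is complete and has bounded curvature, as is automatic on a closed manifold. We prove that every geodesic ball of radius half the injectivity radius is PS-tight, and is a Darboux ball if $n=1$. The estimate involves neither the curvature bound, nor the dimension, nor the rotation speed. The constant $1/2$ is optimal in every dimension, and the examples showing this also show that the convexity radius estimate of Etnyre, Komendarczyk and Massot is optimal. The main tool is Legendrian contact homology truncated at a gap in the lengths of Reeb chords.
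\end{abstract}

\maketitle

\section{Introduction}

By Darboux's theorem a contact structure has no local invariants. A Riemannian metric allows one to ask how far the word ``local'' extends. Let $(M^{2n+1},\xi)$ be a contact manifold with a compatible metric $g$ (see Section~\ref{S:metrics}). Etnyre, Komendarczyk and Massot \cite{EKM12,EKM16} consider the supremum of the radii $r<\inj(g)$ such that all open geodesic balls of radius $r$ have a given property. It is called
\begin{itemize}
\item the \emph{Darboux radius} $\delta(\xi,g)$ if the property is to embed in the standard contact $\R^{2n+1}$;
\item the \emph{PS-tightness radius} $\tauPS(\xi,g)$ if it is to contain no bordered Legendrian open book, or \BLOB\ (see Section~\ref{SS:blob});
\item the \emph{tightness radius} $\tau(\xi,g)$ if it is to be tight in the sense of \cite{BEM}.
\end{itemize}
One has $\delta\le\tauPS\le\tau$, with equalities in dimension $3$ by \cite{El92}. The main estimate \cite[Theorem~1.1]{EKM16} is
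\begin{equation}\label{eq:EKM}
\tauPS(\xi,g)\ge\conv(g),\quad\text{so that}\quad
\tauPS(\xi,g)\ge\min\Bigl\{\inj(g),\frac{\pi}{2\sqrt K}\Bigr\}\ \text{ if }\sec(g)\le K,
\end{equation}
where $\conv(g)$ is the largest radius, at most $\inj(g)$, below which geodesic spheres are convex. For complete metrics of bounded curvature, \cite[Theorems~1.5 and~1.7]{EKM16} bound $\delta$ from below by the minimum of $\inj(g)/2$ and further terms which depend on the curvature and the rotation speed of $\xi$.

\subsection{A curvature-free estimate for $\tauPS$}
We show that half the injectivity radius alone is a lower bound.

\begin{theorem}\label{thm:main}
Let $g$ be a complete metric of bounded sectional curvature compatible with $(M^{2n+1},\xi)$, for instance any compatible metric on a closed manifold. Then every \BLOB\ in $M$ has diameter at least $\inj(g)$. Consequently
\[
\tau(\xi,g)\ge\tauPS(\xi,g)\ge\tfrac12\inj(g),
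\]
and $\delta(\xi,g)\ge\frac12\inj(g)$ if $M$ has dimension $3$.
\end{theorem}

A ball of radius less than $\inj(g)$ lifts to the universal cover $(\widetilde M,\tilde g)$. This gives the following extension of \cite[Corollary~1.2]{EKM16}, which assumes non-positive curvature.

\begin{corollary}
Under the same hypotheses $\tauPS(\xi,g)\ge\min\{\inj(g),\frac12\inj(\tilde g)\}$. If $g$ has no conjugate points then $\widetilde M$ is PS-tight and $\tauPS(\xi,g)=\inj(g)$.
\end{corollary}

\begin{remark}
The new bound can exceed $\conv(g)$ by an arbitrarily large factor. Let $(S,g_S)$ be the universal cover of one of Gulliver's closed surfaces, which have non-convex geodesic circles but no conjugate points \cite{Gu}, and let $d\lambda$ be its area form. The metrics $(dz+\theta'\lambda)^2+g_S$ on $\R\times S$ are compatible with $\ker(dz+\theta'\lambda)$ and have cocompact isometry groups. As $\theta'\to0$ they converge to the product metric, so $\inj\to\infty$ while $\conv$ stays bounded.
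\end{remark}

Theorem~\ref{thm:main} comes from a statement about the Reeb flow $\varphi_t$ of a contact form $\alpha$. It says that a \BLOB\ has Reeb chords of \emph{every} length below the shortest period.

\begin{theorem}\label{thm:chords}
Let $T>0$ and assume that either
\begin{itemize}
\item[(i)] $M$ is closed and $\alpha$ has no closed Reeb orbit of period at most $T$, or
\item[(ii)] $\alpha$ is the unit contact form of a complete compatible metric $g$ of bounded curvature, and $T<\inj(g)$.
\end{itemize}
Then $N\cap\varphi_T(N)\ne\emptyset$ for every \BLOB\ $N\subset M$.
\end{theorem}

By case (i), Theorem~\ref{thm:main} holds on a closed manifold for any metric in which the Reeb orbits are unit speed geodesics.

\subsection{Optimality}
In \cite{EKM12} it is asked whether $\tau=\inj$ for compatible metrics, and numerical evidence against this is given. The ratio can in fact be arbitrarily close to $1/2$.

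\begin{theorem}\label{thm:sharp}
For every $n\ge1$ and $\eps>0$ there is a contact structure on $\R^{2n+1}$ with a complete compatible metric of bounded curvature such that
\[
\sec(g)\le1,\qquad \inj(g)\ge\pi-\eps,
\]
and some geodesic ball of radius $\frac\pi2+\eps$ is overtwisted.
\end{theorem}

These metrics have $\conv(g)\ge\pi/2$ when $\eps$ is small. So in no dimension can the constant $1/2$ of Theorem~\ref{thm:main} be increased, and neither $\conv(g)$ nor $\pi/(2\sqrt K)$ can be multiplied in \eqref{eq:EKM} by a constant larger than $1$.

\begin{remark}
Three questions are left open. For $n\ge2$ we do not know whether $\delta\ge\inj(g)/2$. On open manifolds we do not know whether boundedness of the curvature can be dropped; it serves only to confine holomorphic curves. Finally, our extremal examples are open manifolds, and we do not construct closed ones.
\end{remark}

\subsection{Related work}
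The proof of \eqref{eq:EKM} traps holomorphic curves in convex balls, following Hofer and Albers--Hofer \cite{AH}. The same mechanism underlies the contact sphere theorems of \cite{EKM12,GH}. We use no convexity. Our tool is the Chekanov--Eliashberg algebra below an action level, as developed by Dimitroglou Rizell and Sullivan \cite{DRS}, together with the action estimate for short cobordisms studied by Sabloff and Traynor \cite{ST}. Del Pino and Nakamura \cite{dPN} use \cite{DRS} to bound periods of Reeb orbits by the energy needed to stabilize Legendrians near an overtwisted disk. Here the energy of our isotopies is not controlled at all. Instead we use that a gap in the chord lengths makes the truncated algebra insensitive to them, in the spirit of displacement arguments in Hofer geometry. That a small loop kills the algebra goes back to Chekanov and to \cite{EES}. Our use of a \BLOB\ to produce such a loop is inspired by \cite{MNPS,Hu17}.

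\subsection{Outline}
Section~\ref{S:metrics} fixes conventions and confines holomorphic disks in open manifolds. Section~\ref{S:estimate} proves Theorems~\ref{thm:main} and~\ref{thm:chords}. Section~\ref{S:examples}, which is independent of it, proves Theorem~\ref{thm:sharp}.

\section{Metrics compatible with contact structures}\label{S:metrics}

A metric $g$ is \emph{compatible} with $\xi$ if there are a contact form $\alpha$, a complex structure $J_0$ on $\xi$ and a constant $\theta'>0$, the rotation speed, such that the Reeb field $R$ is the unit normal to $\xi$ and $g|_\xi=\frac1{\theta'}d\alpha(\cdot,J_0\cdot)$. The orbits of $R$ are then unit speed geodesics, and a bound on $|\sec(g)|$ gives a bound $\|\nabla R\|\le C_R$ \cite[Propositions~2.6 and~2.11]{EKM16}. For complete $g$ of bounded curvature we therefore have
\begin{equation}\label{eq:flow}
d(x,\varphi_t(x))=t\quad\text{for }0\le t<\inj(g),\qquad \|d\varphi_t\|\le e^{C_R|t|}.
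\end{equation}

An almost complex structure on the symplectization $(\R\times M,d(e^t\alpha))$ is \emph{cylindrical} if it is $\R$--invariant, sends $\partial_t$ to $R$, and restricts to a $d\alpha$--compatible structure on $\xi$. We regard $J_0$ as one of these.

Let $U\subset M$ be open and relatively compact. Legendrians in $U$ are closed and connected unless stated otherwise. A \emph{cobordism of width $w$ in $U$} from $\Lambda_-$ to $\Lambda_+$ is a properly embedded Lagrangian $L\subset\R\times U$ on which $e^t\alpha$ is exact, and which equals $\R\times\Lambda_+$ for $t\ge0$ and $\R\times\Lambda_-$ for $t\le-w$. It is a \emph{filling} if $\Lambda_-=\emptyset$. We use compatible almost complex structures $J$ that are cylindrical for $t\ge0$ and for $t\le -w$.

A \emph{disk} is a finite energy $J$--holomorphic punctured disk $u=(\mathsf a,\mathsf v)$ with boundary on $L$ and exactly one positive puncture, asymptotic to a Reeb chord $c$ of $\Lambda_+$. Let $\ell$ be the length of $c$. If $s\notin(-w,0)$ is a regular value of $\mathsf a$, then $\mathsf v^*\alpha$ is positive along the compact curve $\{\mathsf a=s\}$. Stokes' theorem gives
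\begin{equation}\label{eq:stokes}
\int_{\mathsf a=s}\mathsf v^*\alpha\le e^w\ell,\qquad
\int_{\mathsf a\notin[-w,0]}\mathsf v^*d\alpha\le2e^w\ell,\qquad
\int_{\mathsf a\in[-w,0]}u^*d(e^t\alpha)\le\ell .
\end{equation}
In particular the negative asymptotes have total length at most $e^w\ell$.

\begin{lemma}\label{lem:confine}
Let $g$ be a complete compatible metric of bounded curvature and let $T_1<\inj(g)$. Suppose that $J=J_0$ outside $\R\times Q$, where $Q\supset U$ is compact. Then the projections to $M$ of all disks with $e^w\ell\le T_1$ lie in one compact set.
\end{lemma}

\begin{proof}
Let $\Omega$ be the part of the domain of $u$ where $d(\mathsf v,Q)>T_1+1$. We first bound its area for the metric $dt^2+g$. The part with $\mathsf a\in[-w,0]$ has bounded area by \eqref{eq:stokes}.

Let $s\notin[-w,0]$ be a regular value, and let $\gamma$ be the image under $\mathsf v$ of a component of $\{\mathsf a=s\}$ that meets $\Omega$. Parametrize it by $[0,l]$ so that $\gamma'=R+\zeta$ with $\zeta\in\xi$. Then $l\le T_1$. Let $e(\gamma)$ be the integral of $|\zeta|^2$ over the part of $\gamma$ outside $Q$. We claim that $l\le C\,e(\gamma)$ with $C$ independent of $u$.

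If $\gamma$ meets $Q$, it has a subarc outside $Q$ of Riemannian length at least $T_1+1$. On this subarc $\int|\zeta|\ge1$, so $e(\gamma)\ge1/T_1\ge l/T_1^2$. If $\gamma$ misses $Q$, it is closed. The curve $\sigma\mapsto\varphi_{l-\sigma}(\gamma(\sigma))$ then joins $\varphi_l(\gamma(0))$ to $\gamma(0)$, and \eqref{eq:flow} gives
\[
l=d\bigl(\varphi_l(\gamma(0)),\gamma(0)\bigr)\le e^{C_RT_1}\int|\zeta|\le e^{C_RT_1}\sqrt{l\,e(\gamma)} .
\]
This proves the claim.

Where $u$ is $J_0$--holomorphic its area form is $d\mathsf a\wedge\mathsf v^*\alpha+\frac1{\theta'}\mathsf v^*d\alpha$. Where $d\mathsf a\ne0$ the second term equals $|\zeta|^2\,d\mathsf a\wedge\mathsf v^*\alpha$. By the coarea formula and the claim, the area of $\Omega\cap\{\mathsf a\notin[-w,0]\}$ is at most $\frac{C+1}{\theta'}\int_{\mathsf a\notin[-w,0]}\mathsf v^*d\alpha$, which is bounded.

The curvature is bounded and $\inj(g)>0$, so the monotonicity lemma \cite{Si} holds for $J_0$ with uniform constants. Each ball of a fixed small radius centered on $u(\Omega)$ and far from $\R\times Q$ thus contains a definite amount of area. As the domain of $u$ is connected, $d(\mathsf v,Q)$ is bounded.
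\end{proof}

\section{The tightness radius estimate}\label{S:estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:chords}]
For every $T<\inj(g)$, a \BLOB\ contains two points $x$ and $\varphi_T(x)$. They are at distance $T$ by \eqref{eq:flow}. So its diameter is at least $\inj(g)$, whereas a compact subset of an open ball of radius $\inj(g)/2$ has smaller diameter.
\end{proof}

We prove Theorem~\ref{thm:chords} by contradiction. If $N\cap\varphi_T(N)=\emptyset$, there are $T_0<T<T_1$ and a connected, relatively compact neighborhood $U$ of $N$ such that
\begin{itemize}
\item[(G1)] $U\cap\varphi_t(U)=\emptyset$ for all $t\in[T_0,T_1]$;
\item[(G2)] no closed Reeb orbit has period at most $T_1$.
\end{itemize}
In case (ii) we take $T_1<\inj(g)$, and (G2) follows from \eqref{eq:flow}. In that case all almost complex structures will equal $J_0$ outside $\R\times Q$, where $Q$ is the closed $T_1$--neighborhood of $U$. Fix $w>0$ with $e^wT_0<T_1$.

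A chord is \emph{short} if its length is less than $T_0$. A Legendrian $\Lambda\subset U$ is \emph{generic} if its short chords are nondegenerate. Let $\A(\Lambda)$ be the free unital $\Z/2$--algebra on these finitely many chords, with $\A(\emptyset)=\Z/2$. We use the following standard facts.

\begin{theorem}[\cite{Ek,EHK}, {\cite[Section~3]{DR16a}}, \cite{DRS}]\label{thm:lch}
\
\begin{itemize}
\item[(a)] Let $\Lambda\subset U$ be generic. A generic cylindrical $J$ is regular for disks with boundary on $\R\times\Lambda$ and positive puncture at a short chord. Counting the rigid ones modulo $\R$ defines a derivation $\partial$ of $\A(\Lambda)$, the coefficient of $b_1\cdots b_k$ in $\partial c$ being the number of disks with positive puncture $c$ and negative punctures $b_1,\dots,b_k$.
\item[(b)] Given a cobordism of width $w$ in $U$ between generic Legendrians $\Lambda_\pm$, and regular $J_\pm$, counting rigid disks for a generic interpolating $J$ defines a unital algebra map $\Phi\colon\A(\Lambda_+)\to\A(\Lambda_-)$ with $\Phi\partial_+=\partial_-\Phi$.
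\end{itemize}
\end{theorem}

Let us check that these results apply. By \eqref{eq:stokes}, every chord or orbit occurring in a disk with a short positive puncture, or in a limit of such disks, has length less than $T_1$. By (G2) no closed orbit occurs, so only disks with one positive boundary puncture are involved. If $M$ is open, Lemma~\ref{lem:confine} keeps all disks in a compact part of $M$, and the proofs of the closed case apply unchanged. In general $\Phi$ may increase lengths by the factor $e^w$, and so need not respect a truncation. Here (G1) says that every chord of length less than $T_1$ is short. This is the key point.

An \emph{augmentation} is a unital algebra map $\epsilon\colon\A(\Lambda)\to\Z/2$ with $\epsilon\partial=0$. The proof of Theorem~\ref{thm:chords} has four steps. The first says that augmentations survive all isotopies in $U$.

\begin{proposition}\label{prop:transport}
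If $\Lambda$ has a filling of width $w/2$ in $U$, then every generic Legendrian isotopic to $\Lambda$ in $U$ has an augmentation for every regular $J$.
\end{proposition}

The second provides such fillings. Let $P$ be an $n$--manifold, and give $J^1P$ the contact form $dZ-p\,dx$. Let $h\colon P\to\R$ have $0$ as a regular value, with $\{h\ge0\}$ compact and connected and $\{h=0\}$ nonempty. For $W=h^{3/2}$, the \emph{double} $\Lambda(W)\subset J^1P$ is the closed Legendrian with front $Z=\pm W$.

\begin{proposition}\label{prop:filling}
Suppose a neighborhood of the zero section over $\{h\ge0\}$ is contact embedded in $U$, preserving coorientations. Then for small $s>0$ the double $\Lambda(sW)$ has a filling of width $w/2$ in $U$.
\end{proposition}

The third provides Legendrians without augmentation. A \emph{shrinking loop} is a smooth family $\Lambda_a$, $0\le a\le a_0$, of maps from a closed connected $n$--manifold to $U$ with the following properties. For $a>0$ they are Legendrian embeddings. The map $\Lambda_0$ is injective, and is an immersion except at one point, with image $o$. In a fixed contact chart centered at $o$, with form $dz-\sum y_j\,dx_j$ and the given coorientation, $\Lambda_a$ is the Legendrian with front
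\begin{equation}\label{eq:loop}
z=\pm x_1^{3/2}\bigl(a+|x'|^2-x_1\bigr),\qquad x'=(x_2,\dots,x_n).
\end{equation}

\begin{proposition}\label{prop:loop}
If $\Lambda_a$ is a shrinking loop, then some generic Legendrian isotopic to $\Lambda_{a_0}$ in $U$ has, for some regular $J$, a short chord $c$ with $\partial c=1$.
\end{proposition}

The last step is the only one involving the \BLOB.

\begin{proposition}\label{prop:blob}
Every neighborhood $U$ of a \BLOB\ contains doubles $\Lambda(sW)$ as in Proposition~\ref{prop:filling} which, for all small $s$, are Legendrian isotopic in $U$ to the member $\Lambda_{a_0}$ of a shrinking loop.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:chords}]
The four propositions give a generic Legendrian with an augmentation $\epsilon$ and a chord with $\partial c=1$. Then $0=\epsilon(\partial c)=1$, which is absurd.
\end{proof}

\subsection{Transporting augmentations}

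\begin{proof}[Proof of Proposition~\ref{prop:transport}]
Subdivide the isotopy and perturb the division points. We obtain generic Legendrians $\Lambda^0,\dots,\Lambda^m$, the last being the given one, such that each is the image of the previous one (with $\Lambda^{-1}=\Lambda$) under the time one map of a contact Hamiltonian $H_i$. The $H_i$ are supported in a fixed compact subset of $U$ and are as $C^2$--small as we wish.

Fix a function $\chi(t)$ equal to $0$ for $t\le-w/3$ and to $1$ for $t\ge-w/6$. If $H_i$ is small enough, the time one map of $\chi(t)e^tH_i$ sends $\R\times\Lambda^{i-1}$ to a cobordism of width $w/2$ from $\Lambda^{i-1}$ to $\Lambda^i$. Concatenating the first of these with the given filling yields a filling of $\Lambda^0$ of width $w$. Its map $\Phi$ is an augmentation of $\Lambda^0$. Composing it with the maps of the other cobordisms gives an augmentation of $\Lambda^m$.
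\end{proof}

\subsection{Fillings of thin doubles}

\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Write $\alpha=e^\kappa(dZ-p\,dx)$. Multiplying $1$--jets by a positive function on $P$ is a contactomorphism which takes doubles to doubles. Using it, we may assume that $\kappa=0$ on the zero section. With $\sigma=e^{t+\kappa}$ the Liouville form is $\sigma(dZ-p\,dx)$.

Choose $e^{-w/2}<\sigma_0<\sigma_1<1$ and a smooth function $m(\sigma)$ with $m=0$ for $\sigma\ge\sigma_1$, $m'<0$ for $\sigma<\sigma_1$, and $m(\sigma_0)>\max h$. The set $\{(\sigma,x,\nu):\nu^2=h(x)-m(\sigma)\}$ is a smooth manifold. Map it to the symplectization by
\[
p=\tfrac32 s\nu\,dh,\qquad Z=s\nu\bigl(\nu^2-\tfrac32\sigma m'(\sigma)\bigr).
\]
This map is injective because $Z$ has the sign of $\nu$. It is an immersion because $(dh,m')\ne0$ where $\nu=0$. The Liouville form pulls back to $d(\sigma Z-s\sigma\nu^3)$. The image is empty for $\sigma\le\sigma_0$ and is the cylinder over $\Lambda(sW)$ for $\sigma\ge\sigma_1$. As $s\to0$ it approaches the zero section, where $\sigma=e^t$. So for small $s$ it is a filling of width $w/2$ in $U$.
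\end{proof}

\subsection{Shrinking loops}

\begin{proof}[Proof of Proposition~\ref{prop:loop}]
By the contact disk theorem \cite[Theorem~2.6.7]{Ge} we may assume, after a contact isotopy supported in $U$, that $\alpha=dz-\sum y_j\,dx_j$ on a fixed neighborhood $V$ of $o$. There $\Lambda_a$ is parametrized by $(\nu,x')$, with
\[
x_1=\nu^2,\qquad y_1=\tfrac32\nu(a+|x'|^2)-\tfrac52\nu^3,\qquad y_j=2\nu^3x_j\quad(j\ge2).
\]
This model has one chord $c$. It is nondegenerate and runs from $(-\nu_0,0)$ to $(\nu_0,0)$, where $\nu_0^2=3a/5$. Its length tends to $0$ with $a$. The lengths of all other chords stay bounded below, since $\Lambda_0$ is embedded away from $o$. For small $a$, a disk with positive puncture $c$ thus has no negative puncture.

Fix a cylindrical $J$ which on $V$ lifts the complex structure of $\C^n$, with coordinates $\zeta_j=x_j+iy_j$. By \eqref{eq:stokes}, the area of such a disk in any slab $|t-t_0|\le1$ tends to $0$ with $a$, uniformly in $t_0$. On a fixed spherical shell around $o$ in $V$ the $\Lambda_a$ converge smoothly to an embedded Legendrian. So for small $a$ the monotonicity lemma with boundary \cite{Si} prevents the disk from crossing the shell. The same argument applies to the model in $\R^{2n+1}$. By \cite[Theorem~2.1]{DR16b}, our disks modulo $\R$ then correspond bijectively to holomorphic disks in $\C^n$ with boundary on the projection of the model and one positive corner, and this correspondence preserves regularity.

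Consider such a disk and its component $F=\zeta_j$ for some $j\ge2$. On the boundary $F\in e^{i\beta(\nu)}\R$, where $\beta(\nu)=\arctan(2\nu^3)$, and $F\to0$ at the puncture. We claim that $F=0$. If not, its image is open and bounded, with frontier in a closed double cone around $\R$. So the image lies in one half of this cone, whose angle is less than $\pi$. By Hopf's lemma $F$ has no zero on the boundary either. Thus $\log F$ is defined, and after a change of sign $\arg F=\beta(\nu)$ on the boundary. Use a strip coordinate $s+i\sigma\in[0,\infty)+i[0,1]$ at the puncture. As the puncture is positive, $\nu\to-\nu_0$ along $\sigma=0$ and $\nu\to\nu_0$ along $\sigma=1$. The Cauchy--Riemann equations give
\[
\frac d{ds}\int_0^1\log|F|\,d\sigma=\arg F(s+i)-\arg F(s)\longrightarrow2\beta(\nu_0)>0,
\]
contradicting $F\to0$.

Hence the disk lies in $\C\times\{0\}$, with boundary on the curve $(\nu^2,\frac32a\nu-\frac52\nu^3)$. This curve encloses a single bounded region, whose area is the length of $c$. So there is exactly one disk, the Riemann map of that region.

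The linearized problem at this disk splits into $n$ scalar problems. The first is that of an embedded polygon with a convex corner, which is regular and rigid. The others ask for a function $F$ as above. Let $E$ be a nowhere vanishing holomorphic function with argument $\beta(\nu)$ on the boundary. It grows at the puncture at the rate $2\beta(\nu_0)\in(0,\pi)$. Division by $E$ gives the problem of functions that are real on the boundary and vanish at the puncture, which has no kernel and no cokernel. So the disk is regular and rigid.

By compactness, a small perturbation of $\Lambda_a$ and $J$ making them generic leaves exactly one disk at $c$. Thus $\partial c=1$.
\end{proof}

\subsection{Bordered Legendrian open books}\label{SS:blob}

Following \cite{MNW}, a \BLOB\ is a compact connected $(n+1)$--submanifold $N\subset M$ with nonempty Legendrian boundary, equipped with two pieces of data. The first is a nonempty closed submanifold $B$ of codimension $2$ in its interior, the binding, with a neighborhood $B\times D^2$. The second is a fibration $\theta\colon N\setminus B\to\R/2\pi\Z$ which is the angle of $D^2$ near $B$, and whose fibers are Legendrian and transverse to $\partial N$. The germ of $\xi$ along $N$ is determined by the $1$--form $\alpha|_{TN}$, taken up to a positive factor; see \cite[Theorem~I.1.3]{Ni} or \cite{Hu15}.

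\begin{proof}[Proof of Proposition~\ref{prop:blob}]
We take the double of a page and open it like a book, until its two sheets nearly meet on the opposite page.

\smallskip\noindent\emph{Step 1: a model.}
Write $\alpha|_{TN}=f_0\,d\theta$ on $N\setminus B$. Wherever $\alpha|_{TN}$ vanishes its differential does not, since $\xi$ has no isotropic subspace of dimension $n+1$. So near $B$ this form is a nonvanishing multiple of $r^2d\theta$, and the zero set of $f_0$ is a regular hypersurface, transverse to the fibers and containing $\partial N$. Replace $N$ by the closure of a component of $N\setminus f_0^{-1}(0)$ that meets $B$, and reverse $\theta$ if necessary. We may then assume that $f_0>0$ away from $B\cup\partial N$.

Put $y=r^2$ near $B$. Near $\partial N$ let $y\ge0$ be a collar coordinate with $\theta$ independent of $y$, and enlarge $N$ abstractly by a collar $-y_0<y\le0$. Choose a function $f$ which equals $y$ where $y<y_0$, is positive elsewhere, and is invariant under a lift of $\partial_\theta$ that respects the product structures near $B$ and $\partial N$. Then $\alpha|_{TN}$ is a positive multiple of $f\,d\theta$. The fiber $P$ of the enlarged $N\setminus B$ is connected, since $\theta$ has degree one on a meridian of $B$. It has an \emph{inner end} $B\times(0,y_0)$ and an \emph{outer end} $F\times(-y_0,y_0)$. The monodromy $\mu$ preserves $f$, is the identity on the inner end, and is of the form $\mu_F\times\mathrm{id}$ on the outer end.

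Let $X$ be the quotient of $J^1P$ by the contactomorphism
\[
\Gamma\colon j^1q\longmapsto j^1(q\circ\mu+2\pi f).
\]
Over an end, let $\theta$ denote the momentum dual to $y$ and put $z=Z-y\theta$. The contact form becomes $dz+y\,d\theta-\lambda$, with $\lambda$ the Liouville form of $T^*B$ or $T^*F$. The map $\Gamma$ fixes $y$ and $z$ and adds $2\pi$ to $\theta$. Over the inner end we put $y=r^2$ and complete $X$ by adding the locus $r=0$. The Legendrians $j^1(\theta f)$ over $\{f\ge0\}$, $\theta\in\R$, together with $B\times\{r=z=0\}$, form a copy of $N$ on which the contact form restricts to $f\,d\theta$. We may therefore assume that $U$ is a neighborhood of $N$ in $X$.

Fix $\rho<y_0/10$ such that $U$ contains the points over both ends with zero momentum along $B$ or $F$, and with
\begin{equation}\label{eq:box}
|y|\le3\rho,\qquad |z|\le100\rho .
\end{equation}

\smallskip\noindent\emph{Step 2: opening the book.}
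Let $P_1\subset P$ be the complement of $\{y<\rho\}$ in the inner end and of $\{y<\rho/2\}$ in the outer end. Define $k$ on $P_1$ to be $f$, except on the ends. There it is a function of $y$, with $k'>0$ in the interior of $P_1$, such that
\begin{itemize}
\item on the inner end, $k=(y-\rho)^{3/2}$ near $y=\rho$ and $k=y$ for $y\ge2\rho$;
\item on the outer end, $k=y-\rho$ for $y\le2\rho$ and $k=y$ for $y\ge3\rho$.
\end{itemize}
Let $\eta>0$ be small. Put $W=\pi f-\eta k$, except where $y<2\rho$ in the inner end and where $y<\rho/2$ in the outer end. In those two regions continue $W$ as a function of $y$, with $0<W'<\pi$, down to a value $y_*$ near which $W=(y-y_*)^{3/2}$. This is possible with $y_*=\eta\rho/10$ in the inner end and $y_*=-\rho$ in the outer end, since in both cases the required average slope lies in $(0,\pi)$.

For $0<s\le1$ the double $\Lambda(sW)$ embeds in $X$. Indeed, $\theta=\pm sW'$ lies in $(-\pi,\pi)$ over the parts $y\le3\rho$ of the ends, and $Z/f=\pm s(\pi-\eta)$ elsewhere, while $\Gamma$ changes these quantities by $2\pi$. The double lies in the region \eqref{eq:box} in the first case and in $N$ in the second. So the doubles $\Lambda(sW)$ form a Legendrian isotopy in $U$, and for small $s$ they are as in Proposition~\ref{prop:filling}.

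\smallskip\noindent\emph{Step 3: passing over the binding.}
Over the inner end, $\Lambda(W)$ is the product of $B$ with a Legendrian arc $\gamma$ in $(\R^3,dz+r^2d\theta)$. For $r^2\ge2\rho$ this arc consists of the two rays $\{\theta=\pm(\pi-\eta),\,z=0\}$. The front $Z=\pi y\pm\eta k$ defines a second Legendrian arc $\gamma'$ ending in the same rays. We claim that $\gamma$ and $\gamma'$ are Legendrian isotopic within \eqref{eq:box}, relative to $\{r^2\ge2\rho\}$.

Extend the rays to infinity. The projections of $\gamma$ and $\gamma'$ to the $(r,\theta)$--plane are embedded, so a compactly supported isotopy of embedded arcs joins them. The integral of $r^2d\theta$ vanishes on both. We can keep it zero during the isotopy by adding a bump far out on one ray. The isotopy then lifts to a compactly supported Legendrian isotopy. The contact dilations $(r,z)\mapsto(cr,c^2z)$ preserve the rays. Shrinking $\gamma$ by a dilation, performing the shrunken isotopy, and expanding again proves the claim.

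After applying $\Gamma$ to the lower sheet, we see that $\Lambda(W)$ is isotopic in $U$ to a Legendrian made of two parts. One is the unchanged cap over $\{y\le\rho/2\}$ in the outer end. The other consists of the two sheets $j^1(\pi f\pm\eta k)$ over $P_1$, which meet along the cusp edge $B\times\{\rho\}$.

\smallskip\noindent\emph{Step 4: the loop.}
Write $k=h_1^{3/2}q$, where $h_1$ is smooth, equals $y-\rho$ near the cusp edge and is positive on the rest of $P_1$. The smooth function $q$ is positive on the cusp edge, and its zero set is the regular hypersurface $F\times\{\rho\}$. Choose a point $o$ on the cusp edge and coordinates $(x_1,x')$ centered at $o$ with $x_1=h_1$.

The set $\{q>0\}$ is connected, so we can push a finger of $\{q=0\}$ along an arc towards $o$. This gives a smooth family $q_a$, $0\le a\le a_1$, with $q_{a_1}=q$, such that
\begin{itemize}
\item $0$ is a regular value of $q_a$, and $q_a=q$ near $F\times\{\rho/2\}$;
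\item $q_a>0$ on the cusp edge, except that $q_0(o)=0$;
\item $q_a=a+|x'|^2-x_1$ on a fixed neighborhood of $o$ for $a\le a_0$, where $0<a_0<a_1$.
\end{itemize}
This family does not depend on $\eta$, so we may choose $\eta$ after it.

Let $\Lambda_a$ be the union of the cap and the sheets $j^1(\pi f\pm\eta h_1^{3/2}q_a)$. For small $\eta$ these sheets lie in a small neighborhood of the compact piece $j^1(\pi f)|_{P_1}$ of a page, and this neighborhood embeds in $U$. They meet each other only where $h_1^{3/2}q_a$ and its differential both vanish, that is, along the cusp edge. So $\Lambda_a$ is embedded for $a>0$, and $\Lambda_0$ is injective and singular only over $o$. Subtracting $j^1(\pi f)$ and dividing by $\eta$ gives the model \eqref{eq:loop} near that point. Thus $(\Lambda_a)_{a\le a_0}$ is a shrinking loop, and $\Lambda_{a_0}$ is isotopic in $U$ to the Legendrian $\Lambda_{a_1}$ of Step~3.
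\end{proof}

\section{Overtwisted balls just beyond the convexity radius}\label{S:examples}

We now prove Theorem~\ref{thm:sharp}. In dimension $3$ we remove a thin tube around a Hopf circle of the round sphere, pass to the universal cover, and attach an end in which the contact planes turn very quickly. In higher dimensions we multiply by strongly curved hyperbolic planes.

The parameters are chosen in the following order: $\eps$ is small, $\kappa$ is large depending on $\eps$, and $\eta$ is small depending on both. Constants implicit in $O(\cdot)$ depend only on $n$. We will obtain
\[
\sec(g)\le1+O(\eps),\qquad \inj(g)\ge\pi-O(\eps),
\]
and an overtwisted ball of radius $\frac\pi2+O(\eps)$. The theorem follows by rescaling.

\subsection{The construction}
Put $r_1=\pi/2$ and $r_2=r_1+\eps$. Fix a smooth function $\psi\ge0$ supported in $(r_1,r_2)$ with $\int\psi=\frac12$. Choose a smooth function $D$, positive for $r>0$, with $D''\ge-4D$ and such that
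\begin{itemize}
\item $D=\sin2r$ on $[0,r_1-\eta]$, $D$ is non-increasing on $[r_1-\eta,r_1]$, and $D=\eta$ on $[r_1,r_2]$;
\item $D$ is convex and non-decreasing on $[r_2,\infty)$, $\int_{r_2}^{r_2+\eps}D\ge2$, and $D$ is a multiple of $e^{Ar}$ on $[r_2+\eps,\infty)$, for some $A\ge1/\eps$.
\end{itemize}
On $\R^3$ with cylindrical coordinates let $\alpha_0=a(r)\,dz+b(r)\,d\theta$ be the solution of
\begin{equation}\label{eq:ode}
\alpha_0''=\frac{D'}D\,\alpha_0'-4\eta\psi\,\alpha_0,\qquad
\alpha_0=\cos^2r\,dz+\sin^2r\,d\theta\ \text{ near }r=0,
\end{equation}
where primes denote derivatives in $r$. The Wronskian is $ab'-a'b=D$. So $\alpha_0$ is a contact form, and
\[
g_0=dr^2+\alpha_0^2+(\alpha_0'/2)^2
\]
is a compatible metric of rotation speed $2$. For $r\le r_1-\eta$ it is the round metric $dr^2+\sin^2r\,d\theta^2+\cos^2r\,dz^2$.

Put $\beta=\alpha_0'/D$. Then \eqref{eq:ode} says that $\beta'=-4\psi\alpha_0$ on $[r_1,r_2]$ and that $\beta$ is constant on either side of this interval. Hence $\beta=d\theta-dz$ for $r\le r_1$. With error terms referring to the coefficients of $d\theta$ and $dz$, we get
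\begin{equation}\label{eq:neck}
\alpha_0=d\theta+O(\eps\eta),\qquad \beta=\Bigl(1-4\int_0^r\psi\Bigr)d\theta-dz+O(\eta)\qquad\text{on }[r_1-\eta,r_2].
\end{equation}
For $r\ge r_2$ we have
\begin{equation}\label{eq:end}
\beta=\beta_\infty=-d\theta-dz+O(\eta),\qquad \alpha_0=\alpha_0(r_2)+E\beta_\infty,\qquad E(r)=\int_{r_2}^rD\le2\eps D(r).
\end{equation}

Let $(H,g_H)$ be the product of $n-1$ hyperbolic planes of curvature $-\kappa$, with geodesic polar coordinates $(\rho_i,\phi_i)$ and K\"ahler form $\omega_H$. Put
\[
\lambda=\sum_i\varrho_i^2\,d\phi_i,\qquad \varrho_i^2=\frac2\kappa\bigl(\cosh(\sqrt\kappa\rho_i)-1\bigr).
\]
Then $d\lambda=2\omega_H$ and $|\lambda|\le2\sqrt{(n-1)/\kappa}$, and all covariant derivatives of $\lambda$ are bounded. Our example is $M=\R^3\times H$ with
\[
\alpha=\alpha_0+\lambda,\qquad g=dr^2+\alpha^2+(\alpha_0'/2)^2+g_H .
\]
This metric is compatible with $\ker\alpha$, with rotation speed $2$. For $\kappa\ge\eps^{-2}$ it is $(1+O(\eps))$--bi-Lipschitz to $g_0+g_H$. It is complete, because it is invariant under translations in $z$, and $r$ and the $\rho_i$ are $1$--Lipschitz.

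\subsection{An overtwisted ball}
By \eqref{eq:neck} and \eqref{eq:end}, the curve $(a,b)$ follows within $O(\eta)$ the polygon with vertices $(1,0)$, $(0,1)$, $(-2,-1)$, and reaches the last vertex for some $r\le r_2+\eps$. Up to that point its norm lies in $[\frac12,3]$, and its polar angle $\vartheta$ increases from $0$ past $\pi+\frac13$. Use $\varrho=\sqrt\vartheta$ as radial coordinate. This identifies a subset of $\{r<r_2+\eps,\ |z|<\eps\}$ with
\[
Y=\{\varrho^2<\pi+\tfrac13,\ |z|<\eps\},\qquad \alpha_Y=\cos(\varrho^2)\,dz+\sin(\varrho^2)\,d\theta,
\]
in such a way that $\alpha_0=G\alpha_Y$ with $\frac12\le G\le3$. The manifold $(Y,\alpha_Y)$ is an overtwisted $\R^3$ and does not depend on $\kappa$ or $\eta$.

For $n\ge2$, Casals, Murphy and Presas \cite[Theorem~1.1 and Remark~1.2]{CMP} proved that the product of such a manifold with a standard ball in $\C^{n-1}$, with the form $\alpha_Y+\lambda_{\mathrm{st}}$, is overtwisted once the ball is large enough. We have
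\[
\alpha=G\Bigl(\alpha_Y+\sum_i(\varrho_i/\sqrt G)^2d\phi_i\Bigr),
\]
and the value of $\varrho_i$ at $\rho_i=\eps$ tends to infinity with $\kappa$. So for large $\kappa$, independently of $\eta$, the set $Y\times\{\rho_i<\eps\text{ for all }i\}$ is overtwisted. Each of its points is reached from the origin by moving along the $z$--axis, then radially in $\R^3$, then radially in $H$. This path has length less than $\frac\pi2+(3+\sqrt{n-1})\eps$.

\subsection{Curvature estimates}
Away from the support of $\psi$ the form $\beta$ is closed. So $g$ is locally the Sasakian metric over the K\"ahler product of $H$ and the surface $dr^2+(D/2)^2\beta^2$, whose curvature is $K_0=-D''/D\le4$.

Let $X_1,X_2$ be orthonormal, with horizontal parts $\bar X_1,\bar X_2$. Let $\omega_0,\dots,\omega_{n-1}$ be the values of the area forms of the $n$ surface factors on $(\bar X_1,\bar X_2)$, and let $\omega=\sum\omega_i$. A Sasakian curvature tensor agrees with that of the unit sphere when one argument is the Reeb field \cite{Bl}. Together with O'Neill's formula this gives
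\begin{equation}\label{eq:sasaki}
\sec(X_1,X_2)=1+K_0\omega_0^2-\kappa\sum_{i\ge1}\omega_i^2-|\bar X_1\wedge\bar X_2|^2-3\omega^2 .
\end{equation}
Now $|\omega|\le|\bar X_1\wedge\bar X_2|\le1$ and
\[
\omega_0^2\le(1+\eps)\omega^2+(1+\eps^{-1})(n-1)\sum_{i\ge1}\omega_i^2 .
\]
So $\sec\le1+4\eps$ if $\kappa\ge4(n-1)(1+\eps^{-1})$. Since $D''/D$ is bounded, \eqref{eq:sasaki} also gives a lower bound.

On $[r_1,r_2]$, complete $e^0=dr$, $e^1=\alpha$, $e^2=\alpha_0'/2$ to an orthonormal coframe using coframes of $H$. By \eqref{eq:ode},
\[
de^0=0,\qquad de^1=2e^0\wedge e^2+2\omega_H,\qquad de^2=-2\eta\psi\,e^0\wedge(e^1-\lambda).
\]
For fixed $\eps$ and $\kappa$, these structure equations converge as $\eta\to0$, uniformly with their derivatives, to those of the Sasakian metric over $\R^2\times H$. So for small $\eta$ the curvature is bounded in this region as well, and $\sec\le1+5\eps$.

\subsection{The injectivity radius}
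We use a form of Klingenberg's long homotopy lemma.

\begin{lemma}\label{lem:klingenberg}
Let $(M,g)$ be complete with $\sec(g)\le K$, where $K>0$, and let $C\ge1$. Suppose that on every compact set the identity is homotopic to a constant through maps into $M$ that multiply lengths by at most $C$. Then $\inj(g)\ge\pi/(C\sqrt K)$.
\end{lemma}

\begin{proof}
There are no conjugate points at distance less than $\pi/\sqrt K$. If the conclusion fails, two distinct geodesics $\gamma_0,\gamma_1$ of length less than $\pi/(C\sqrt K)$ therefore have the same endpoints $x,y$. Let $f_s$ be the homotopy. The curves $f_s\gamma_i$ are shorter than $\pi/\sqrt K$, so they lift through $\exp_{f_s(x)}$ to paths starting at $0$, in the ball where this map is a local diffeomorphism. The endpoints of the two lifts depend continuously on $s$ and have the same image $f_s(y)$. Hence the set of $s$ for which they coincide is open and closed. But they differ when $f_s$ is the identity and coincide when it is constant.
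\end{proof}

Put $m=\sin(\min\{r,r_1\})$. By \eqref{eq:neck} and \eqref{eq:end}, and because $D\ge\eta$ for $r\ge r_1-\eta$, the metric $g_0$ is $(1+O(\eps))$--bi-Lipschitz to
\begin{align*}
g_1&=dr^2+m^2d\theta^2+(D/2m)^2dz^2&&\text{on }\{r\le r_2\},\\
g_2&=dr^2+d\theta^2+(D/2)^2\beta_\infty^2&&\text{on }\{r\ge r_2\}.
\end{align*}
Contract $\R^3$ in three stages.
\begin{enumerate}
\item Apply $r\mapsto\min\{r,s\}$ with $s$ decreasing to $r_2$. This does not increase $g_2$--lengths, as $D$ is non-decreasing on $[r_2,\infty)$.
\item Apply $z\mapsto sz$ with $s$ decreasing from $1$ to $0$. This does not increase $g_1$--lengths.
\item On the remaining disk apply $r\mapsto sr$. This does not increase $g_1$--lengths, as $m$ is non-decreasing.
\end{enumerate}
The radial contraction of $H$ does not increase lengths either. So Lemma~\ref{lem:klingenberg} applies to $g$ with $C=1+O(\eps)$ and $K=1+5\eps$, and $\inj(g)\ge\pi-O(\eps)$. This completes the proof of Theorem~\ref{thm:sharp}.\qed

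\end{document}
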